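\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\vre}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cut}{\operatorname{Cut}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Length multiplicities]{Uniform bounds for length multiplicities on generic hyperbolic surfaces of large systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\vre>0$, a generic closed hyperbolic surface of sufficiently large systole has $O(e^{\vre L})$ closed geodesics of any given length $L$. The bound holds for every length, with no exceptional set. The prime geodesic theorem gives the exponent $3/4$, and on arithmetic surfaces no exponent below $1/2$ is possible. We prove a similar bound for the number of conjugacy classes with a given $\SL_2$-trace function in a free group of large rank. The method is a sieve in which the zeros of the trace function over a non-Archimedean field play the role of primes. It is applied to local deformations of the surface group, which are constructed from a random multicurve.
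\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed oriented hyperbolic surface, and let $m_X(L)$ be the number of oriented closed geodesics on $X$ of length exactly $L$. Using trace identities of R.~Horowitz \cite{ho}, B.~Randol \cite{ra} showed that $m_X$ is always unbounded. In the other direction, the error term in the prime geodesic theorem \cite[\S9.6]{bu} gives
$$
m_X(L)=O_X\left(e^{3L/4}\right).
$$
On an arithmetic surface $m_X(L)\gg e^{L/2}/L$ for arbitrarily large $L$ (see \cite{ls}). Multiplicities on a generic surface are expected to be far smaller \cite{bggs}, but we know of no closed surface for which an exponent below $1/2$ had been proved. In this paper we show that the exponent can be made arbitrarily small.

Two closed geodesics on $X$ are \emph{length-equivalent} if their homotopy classes have equal length in every hyperbolic metric on the underlying surface. We call $X$ \emph{generic} if any two of its closed geodesics of equal length are length-equivalent. Since lengths are real analytic functions on Teichm\"uller space, the non-generic surfaces form a meagre set of measure zero. The problem is thus to bound the size of \emph{every} length-equivalence class. Recall that the systole of $X$ is the length of its shortest closed geodesic.

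\begin{thm}\label{th:surface}
For every $\vre>0$ there exists $R>0$ with the following property. If $X$ has systole at least $R$, then every closed geodesic of length $L$ on $X$ is length-equivalent to $O_X(e^{\vre L})$ closed geodesics. In particular, if $X$ is also generic, then
$$
m_X(L)=O_X\left(e^{\vre L}\right).
$$
\end{thm}

The same question arises for the free group $F_k$ of rank $k$. Two of its elements are \emph{trace-equivalent} if they have the same trace in every representation $F_k\to\SL_2(\mathbb C)$. Trace-equivalent cyclically reduced words have the same length \cite{ho}. There are about $(2k-1)^n$ cyclically reduced words of length $n$.

\begin{thm}\label{th:free}
For every $\vre>0$ there exists $k_0$ such that for $k\ge k_0$, every cyclically reduced word of length $n$ in $F_k$ is trace-equivalent to $O_k(k^{\vre n})$ cyclically reduced words.
\end{thm}

\begin{remark}\label{rem}{\rm
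For $\vre\le1/2$ one can take $R=k_0=\exp(\vre^{-A})$ with an absolute constant $A$. In large genus, the surfaces of systole at least $R$ make up a positive proportion of moduli space for the Weil--Petersson volume \cite{mp}. Genericity is needed in the bound for $m_X$, because arithmetic surfaces can have arbitrarily large systole \cite{bs}. We do not prove that $m_X(L)=e^{o(L)}$ on a fixed surface. This would imply the corresponding bound in $F_2$, which our method does not reach.
}\end{remark}

Length and trace equivalence have been studied by J.~Anderson \cite{an}, C.~Leininger \cite{le}, and I.~Kapovich, G.~Levitt, P.~Schupp and V.~Shpilrain \cite{klss}. Horowitz's construction gives classes whose size is a power of $L$ \cite[\S3.7]{bu}. The closest earlier result is due to Y.~Hao \cite{hao}, who showed that generic surfaces in a large part of moduli space have at least $e^{(1-\vre)L}$ distinct lengths up to $L$. This controls multiplicities on average, but gives no bound for an individual length.

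To prove the theorems we degenerate a representation to an action on a tree, as in \cite{ms}, keeping one free parameter $u$. A geodesic becomes a path in the tree, which folds back on itself when $u$ is close to a zero of the trace. Along a fold, the past of the geodesic determines its future. All members of an equivalence class share the same zeros, so each zero sifts the class, and Proposition \ref{p:sieve} shows that few choices survive. Where many zeros cluster, we specify them by pointing to an earlier part of the path, an idea taken from Lempel--Ziv coding \cite{zl}. The degenerations combine twisting cocycles \cite{em} with an alternating shear around a quadrilateral. The curves along which we twist are percolation interfaces of the kind studied in \cite{bes}.

\section{A sieve for paths in trees}

Let $\mathbb K$ be the algebraically closed field of Hahn series in $t$ with complex coefficients and real exponents. We write $v$ for its valuation, with $v(t)=1$, and set $\mathfrak m=\{u:v(u)>0\}$. The group $\SL_2(\mathbb K)$ acts on a real tree with a base point $o$, where $d(o,go)=-2\min_{a,b}v(g_{ab})$. The directions at $o$ are indexed by $\mathbb P^1(\mathbb C)$, and $g$ has translation length $\max(0,-2v(\tr g))$ (see \cite{ms}). We set $D(\theta)=\operatorname{diag}(t^{-\theta/2},t^{\theta/2})$.

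A \emph{chain} of period $n$ is an $n$-periodic sequence of matrices $g_j\in\SL_2(\mathbb C(u))$ which are regular at $u=0$ and whose upper left entries are not identically zero. Let $k_j$ be the order of vanishing of that entry at $u=0$. For an interval $I$, let $K(I)$ be the sum of $k_j$ over the integers in its interior. For $u\in\mathfrak m$ the chain defines a unit speed path
$$
f_u(j+\theta)=g_0D(1)\cdots g_{j-1}D(1)\,g_jD(\theta)\,o,\qquad 0\le\theta\le1.
$$
We extend it to $\mathbb R$ by $f_u(x+n)=Wf_u(x)$, where $W=g_0D(1)\cdots g_{n-1}D(1)$. The function $T(u)=t^{n/2}\tr W$ reduces modulo $\mathfrak m$ to the product of the upper left entries. It therefore has $k_1+\dots+k_n$ zeros in $\mathfrak m$, counted with multiplicity.

A \emph{disc} of depth $\sigma>0$ is a set $B(u,\sigma)=\{u':v(u'-u)\ge\sigma\}$ with $u\in\mathfrak m$. We write $v_\zeta(p)$ for the least valuation of a function $p$ on a disc $\zeta$. The backtracking on $I=[x,y]$ is
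$$
b_I(\zeta):=\min_{u\in\zeta}\tfrac12\bigl(|I|-d(f_u(x),f_u(y))\bigr).
$$
This is the minimum of $v_\zeta$ over the entries of $t^{|I|/2}D(\cdot)g_jD(1)\cdots g_{j'}D(\cdot)$, where $j,\dots,j'$ are the integers interior to $I$. Up to factors of valuation zero these entries are polynomials in $u$, and a polynomial attains its least valuation on $\zeta$ outside finitely many residue classes. Since $\mathbb C$ is uncountable, some point of $\zeta$ attains the minimum for $T$ and for all $I$ with rational ends, hence for all $I$. Only countably many chains occur in each application. We fix in each disc $\zeta$ one point that serves for all of them, and denote the corresponding path by $f_\zeta$. Note that $b_I$ is superadditive in $I$, and grows by at most $e$ when $I$ is lengthened by $e$.

Given finitely many discs, a general $\mathbb C$-linear combination $p$ of the four entries satisfies $v_\zeta(p)=b_I(\zeta)$ whenever $\zeta$ contains one of them. It has $K(I)$ zeros $r\in\mathfrak m$, and $v_{B(u,\sigma)}(p)=\sum_r\min(\sigma,v(u-r))$. Hence $b_I(B(u,\sigma))$ is a concave nondecreasing function of $\sigma$ which tends to $0$ as $\sigma\to0$. Its left derivative is an integer $\nu_I(B(u,\sigma))$, and
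\begin{equation}\label{eq:sub}
\sum_{q}\nu_I(\zeta_q)\le\nu_I(\zeta)\le K(I)\qquad\text{for disjoint discs }\zeta_q\subset\zeta.
\end{equation}

We shall often use the following covering fact. A finite family of intervals has a subfamily with the same union which splits into two families of disjoint intervals.

A \emph{loop} for $\zeta$ is an interval $[x,y]$ with $x<y$ and $f_\zeta(x)=f_\zeta(y)$. Each loop has an integer in its interior. A point lying in no loop is a \emph{cut point}. The set $\Cut(\zeta)$ of cut points is open and $n$-periodic, and it shrinks with $\zeta$. The components of its complement are called \emph{blocks}. Both $b_I(\zeta)$ and $\nu_I(\zeta)$ are additive when $I$ is divided at a cut point. If there are cut points, each block therefore has a \emph{mass}, such that $\nu_I(\zeta)$ is the total mass in $I$ whenever the ends of $I$ are cut points. For such $I$,
\begin{equation}\label{eq:cut}
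\tfrac14|I\setminus\Cut(\zeta)|\le b_I(\zeta)\le\tfrac12|I\setminus\Cut(\zeta)|,
\end{equation}
where the lower bound is the covering fact applied to loops. If $x$ is a cut point, then $f_\zeta(x)$ lies on the axis of $W$, so $v_\zeta(T)=b_{[x,x+n]}(\zeta)$. The same holds for all larger discs, so the total mass in a period is the number of zeros of $T$ in $\zeta$. If there is no cut point, the covering fact shows that $W$ has translation length at most $n/2$, that is, $v_\zeta(T)\ge n/4$.

\begin{lem}\label{l:zero}
If $k_i\ge1$, then $T$ has a zero $u_i\in\mathfrak m$ such that, for every $\sigma>0$ for which $B(u_i,\sigma)$ has cut points, $i$ lies in a block of positive mass.
\end{lem}

\begin{proof}
For small $\sigma$ all half-integers are cut points, and $i$ lies in a block of mass $k_i$. Choose a zero $u$ of $T$ for which the assertion holds on an interval $(0,\sigma_0)$ with $\sigma_0$ as large as possible, and suppose that $\sigma_0<\infty$. Then $\zeta=B(u,\sigma_0)$ has cut points, since otherwise the assertion would be vacuous from $\sigma_0$ on. Take non-integral cut points $x<y$ so close to the ends of the block of $i$ that all integers in $[x,y]$ belong to this block. By left continuity, $\nu_{[x,y]}(\zeta)\ge1$.

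Passing to a subdisc $\zeta'$ of depth $\sigma_0+\delta$ changes distances within two periods by $O(\delta)$. Hence $x$ and $y$ remain cut points for all such $\zeta'$ if $\delta$ is small. So $\nu_{[x,y]}+\nu_{[y,x+n]}$ counts the zeros of $T$ both in $\zeta$ and in each $\zeta'$. It follows that the first inequality in \eqref{eq:sub}, summed over all $\zeta'$, is an equality for both intervals. Thus $\nu_{[x,y]}(\zeta')\ge1$ for some $\zeta'$, and this disc contains a zero $u'$ of $T$. Every block contains an integer, so for the discs between $\zeta'$ and $\zeta$ the only block in $[x,y]$ is that of $i$. The zero $u'$ now contradicts the choice of $u$.
\end{proof}

In the sieve we use several chains at once. They are indexed by \emph{types} $z$, which we write as superscripts.

\begin{prop}\label{p:sieve}
For all $0<\eta<1/100$ and $C_0\ge1$ there exist $P,n_0\ge1$ with the following property. Suppose that $n\ge n_0$ and that we are given
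\begin{itemize}
\item finitely many chains of period $n$ with $\sum_z\sum_{j=1}^nk_j^z\le C_0n$;
\item a set of integers in $[0,n)$, called sites, each site $i$ having a type $z$ such that $k_i^z\ge1$ and
\begin{equation}\label{eq:sparse}
K^z(I)\le C_0+|I|/P\quad\text{whenever } i\in I,\ |I|\le n.
\end{equation}
\end{itemize}
Then there are two families of disjoint intervals $H=[h,h+l)\subset[0,n)$ with integer ends, which together contain all but $\eta n$ of the sites. Each $H$ carries a type $z$, a disc $\zeta$ of depth $l^3$ and an integer $a$. With $\Delta=e^{\sqrt l}$, we have $(C_0+\Delta+1)^5\le e^{\eta l}$, and
\begin{enumerate}
\item[(a)] $a\in[h-\Delta,h]\cap[0,n]$, and for all but $\eta l$ integers $j\in H$ the path $f^z_\zeta$ leaves $f^z_\zeta(j)$ in the direction of $f^z_\zeta(a)$;
\item[(b)] either $n\le\Delta$ and $\zeta$ contains a zero of $T^z$, or $\nu^z_{I'}(\zeta)>0$ for an interval $I'\subset[h-\Delta,h]\cap[0,n]$ with integer ends whose midpoint is a site of type $z$.
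\end{enumerate}
\end{prop}

\begin{proof}
Let $s_0$ be a power of $2$ which is large in terms of $\eta$ and $C_0$, and set $P=s_0^3$ and $C=C_0+2$. Let $s_1$ be the largest power of $2$ not exceeding $n^{1/10}$. We discard the sites within $n^{1/2}$ of $0$ or $n$. When dealing with a site $i$ we use the chain of its type, and write $\zeta_i(\sigma)=B(u_i,\sigma)$ with $u_i$ as in Lemma \ref{l:zero}.

\emph{Stopping depths.} Call $I$ admissible at depth $\sigma$ if $i\in I$, $|I|\le n$ and its ends are cut points for $\zeta_i(\sigma)$. Let $s(i)$ be the least power of two $s\in[s_0,s_1)$ such that
\begin{equation}\label{eq:crowd}
\nu_I(\zeta_i(s))>s+|I|s^{-3}
\end{equation}
for some $I$ admissible at depth $s$. If there is none, let $s(i)=s_1$. For $1\le\sigma\le s(i)$ and $I$ admissible at depth $\sigma$, we have
\begin{equation}\label{eq:loss}
b_I(\zeta_i(\sigma))\le C\sigma^2+3s_0^{-2}|I|.
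\end{equation}
Indeed, the derivative of the left side is at most $C_0+|I|/P$ on $(0,s_0]$. By concavity it is at most $s+|I|s^{-3}$ on $[s,2s]$ for each power of two $s\in[s_0,\sigma)$. If cut points exist at all these depths $s$, the same computation with intervals of length $n$ gives $v_{\zeta_i(\sigma)}(T)\le C\sigma^2+3s_0^{-2}n<n/4$. By induction, cut points exist for all $\sigma\le s(i)$.

Let $\beta_i(\sigma)$ be the block of $i$. By Lemma \ref{l:zero}, the left side of \eqref{eq:loss} is at least $\sigma$. Letting $I$ decrease to the block and using \eqref{eq:cut}, we obtain
\begin{equation}\label{eq:block}
2\sigma\le|\beta_i(\sigma)|\le5C\sigma^2\qquad(1\le\sigma\le s(i)).
\end{equation}

\emph{Predecessors.} Fix $s<s_1$, a type $z$ and a disc $\zeta$ of depth $s$. Consider the sites $i$ of type $z$ with $s(i)=s$ and $\zeta_i(s)=\zeta$. A \emph{predecessor} of such a site is another one, $i'$, with $s^{1/2}\le i-i'\le s^4$. An interval of length $s^4$ contains at most $2s^{1/2}$ of these sites that have no predecessor. Hence an interval $I$ satisfying \eqref{eq:crowd} contains at most
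$$
2s^{1/2}(1+|I|s^{-4})\le2s^{-1/2}\nu_I(\zeta)
$$
of them. Each of the sites lies in such an interval. By the covering fact, the number without a predecessor is $O(s^{-1/2})$ times the number of zeros of $T^z$ in $\zeta$. Summing over $\zeta$, $z$ and $s$ gives $O(C_0s_0^{-1/2}n)$ sites, and we discard these too. They may still serve as predecessors.

\emph{Folds.} Fix a remaining site $i$, put $s=s(i)$, and let $l$ be an integer with
\begin{equation}\label{eq:l}
(20\log s)^2\le l\le s^{1/30}.
\end{equation}
We call the intervals $[ql,(q+1)l)$, $q\in\mathbb Z$, \emph{cells}. A cell is \emph{usable} if it has a triple $(z,\zeta,a)$ satisfying (a) and (b). Let $\beta=\beta_i(l^3)$, and let $V_i(l)$ be the union of the cells meeting $\beta$. We claim that at least one fifth of the cells in $V_i(l)$ are usable.

Take for $z$ the type of $i$, for $\zeta$ the disc $\zeta_i(l^3)$, and for $a$ the left end of $V_i(l)$. We have $\Delta\ge s^{20}$, and $|V_i(l)|=O(Cs^{1/5})$ by \eqref{eq:block}. If $s=s_1$, the first alternative in (b) holds. Otherwise $i$ has a predecessor $i'$, whose block for $\zeta$ has positive mass and length $O(Cs^{1/5})$. Then the second alternative holds for the interval of radius $\lceil s^{1/4}\rceil$ about $i'$.

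To check (a), let $\zeta'=\zeta_i(l)$, and let $G\subset\beta$ be a union of two consecutive cells. Denote by $\nu$ the total mass of the blocks for $\zeta'$ contained in $G$. Then
$$
b_G(\zeta)\le|G\setminus\Cut(\zeta')|+l\nu .
$$
Since $b_G\le l$, this is clear if $\nu\ge1$ or if $G$ misses $\Cut(\zeta')$. In the remaining case concavity gives $b_{[x,y]}(\zeta)=b_{[x,y]}(\zeta')$ for all $x<y$ in $G\cap\Cut(\zeta')$, and we apply \eqref{eq:cut} with $x,y$ tending to the extreme points of this set. Now let $I$ be a slight enlargement of $\beta$, admissible at depth $l^3$. By \eqref{eq:cut}, concavity, \eqref{eq:loss} and \eqref{eq:block},
$$
\sum_Gb_G(\zeta)\le2\bigl(4b_I(\zeta')+l\nu_I(\zeta')\bigr)\le10\,b_I(\zeta')\le\eta^2|\beta|/2 .
$$
So $b_G(\zeta)\le\eta l/2$ with at most $\eta|\beta|/l$ exceptions.

The function $\phi(x)=d(f_\zeta(a),f_\zeta(x))$ has slopes $\pm1$. It decreases on a subset of $V_i(l)$ of measure $b_{V_i(l)}(\zeta)\ge|\beta|/4$. Hence there are at least
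$$
(\tfrac14-2\eta)|\beta|/l-4\ge|V_i(l)|/(5l)
$$
sets $G$ such that $b_G(\zeta)\le\eta l/2$ and $\phi$ decreases on a subset of measure more than $\eta l$ of the second cell of $G$. For such $G$, consider the geodesic joining the images of its ends. The times at which $f_\zeta|_G$ first visits the points of this geodesic fill $G$ up to measure $\eta l$. The distance to $f_\zeta(a)$ is convex along the geodesic, and it is still decreasing at some of these times in the second cell. So it decreases at all of these times in the first cell $H$, and $\phi$ increases on a subset of $H$ of measure at most $\eta l$. Finally, $\phi$ is convex on each $[j,j+1]$, so if it increases just after $j$ then it increases on all of $[j,j+1]$. Thus $H$ satisfies (a), and the claim follows.

\emph{Iteration over scales.} Let $Q=s_0^{2^q}$ with $q\ge0$. Let $J$ be the set of remaining sites with $Q^{1/2}<s(i)\le Q$ which lie in none of the usable cells found above. Let $U(l)$ be the union of the cells of length $l$ that meet $J$, where
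$$
(20\log Q)^2\le l\le Q^{1/60}.
$$
The set $V=\bigcup_{i\in J}V_i(l)$ contains $U(l)$, and $|V|\le(1+O(Cl^{-3}))|U(l^9)|$ by \eqref{eq:block}. Some disjoint intervals $V_i(l)$ cover half of $V$, and their usable cells miss $U(l)$. Therefore
$$
|U(l)|\le0.9\,|V|\le0.95\,|U(l^9)|.
$$
The permitted range contains more than $1+\frac13\log\log Q$ numbers $l=2^{9^m}$, so $|J|\le n(\log Q)^{-1/60}$. The sum over $q$ is $O(n(\log s_0)^{-1/60})$.

For large $s_0$ and $n$, the usable cells thus contain all but $\eta n$ sites. The inequality $(C_0+\Delta+1)^5\le e^{\eta l}$ follows from \eqref{eq:l}, and the covering fact completes the proof.
\end{proof}

We record how (b) will be used. Suppose that $H$, the zeros of all the $T^z$, and the paths on $[0,h]$ are known, and that the type of a site can be read from this information. By \eqref{eq:sub} and \eqref{eq:sparse}, each possible $I'$ leaves at most $C_0+\Delta$ choices for $\zeta$. Hence
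\begin{equation}\label{eq:names}
\text{there are at most $e^{\eta|H|}$ possibilities for $(z,\zeta,a)$.}
\end{equation}
Also $|H|\ge1/\eta$, so there are at most $2\eta n$ intervals $H$, and they can be placed in $\exp(O(\eta\log(1/\eta)n))$ ways. The proof allows $\log P\le(C_0/\eta)^{O(1)}$.

\section{Multicurves and deformations}

We write $X=\Gamma\backslash\mathbb H$ and lift $\Gamma$ to $\SL_2(\mathbb R)$. A multicurve is a union of disjoint simple closed geodesics. We call their lifts to $\mathbb H$ \emph{walls}, and the components of the complement of the walls \emph{chambers}.

\begin{lem}\label{l:curve}
There are absolute constants $c,r>0$ with the following property. For $0<\vre\le1/2$ there is $M\ge1$ with $M=O(\log(1/\vre))$ such that every $X$ of systole at least $10M$ has a finite family of multicurves satisfying:
\begin{enumerate}
\item[(i)] for each of them, distinct walls are at distance at least $c$, and every point of $\mathbb H$ is within $3r$ of a wall;
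\item[(ii)] every closed geodesic, of length $L$ say, is cut by one of them into arcs such that the arcs longer than $M$ have total length at most $\vre L$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Lov\'asz local lemma in the following form (see \cite{hss}). Suppose that finitely many bad events are determined by independent variables, and that each shares variables with at most $N$ others and has probability at most $x(1-x)^N$, where $0<x<1$. Then with positive probability none occurs. Conditioning on this multiplies the probability of an event which shares variables with $N'$ bad events by at most $(1-x)^{-N'}$.

Let $r$ be large and $M\ge100r$. Take a maximal $r$-separated subset of $X$ and its Delaunay triangulation, whose edges have lengths in $[r,2r]$. A ray from a vertex leaves its Voronoi cell through a bisector at distance at least $r/2$. So every direction at a vertex is within $O(e^{-r/2})$ of the direction of an edge. Divide the directions at each vertex into $200$ equal sectors, and colour the vertices black or white independently and uniformly. For each sector, the bad event is that all neighbours in it have the same colour. It has probability $\exp(-\Omega(e^{r/2}))$, and each vertex is involved in $O(e^{2r})$ bad events. The local lemma applies with $x=e^{-10r}$, and we consider the colourings with no bad event.

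Lift such a colouring to $\mathbb H$. From any vertex $y$ we can follow edges of the colour of $y$, turning by at most $\pi/100$ at each step. This gives monochromatic quasi-geodesic rays whose ends come within visual angle $\pi/50$ of every direction at $y$. The convex hull of these ends contains the unit ball about $y$.

Join the midpoints of the two bichromatic edges in each bichromatic triangle. This produces disjoint simple closed curves on $X$. No lift is a closed curve, since there are monochromatic rays on both sides of it. So the curves are essential, and we let the multicurve consist of their geodesic representatives. The rays from $y$ do not cross any lifted curve. Hence $y$, together with its unit ball, lies on the same side of each wall as of the corresponding lifted curve. It follows that a monochromatic edge meets no wall, and that each edge and each triangle meets at most one wall. Moreover, the convex hull of the unit balls about the ends of an edge contains its $c$-neighbourhood, for some $c=c(r)$. A wall that enters this neighbourhood must therefore cross the edge. A segment joining two different walls meets an edge, so it has length at least $c$. Since every vertex lies on a bichromatic edge, (i) follows.

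A geodesic segment of length $M/2$ meets $m=\lfloor M/(20r)\rfloor$ edges with pairwise different ends in $X$. If one of them is black and another is white, the segment crosses a wall. These edges share variables with $O(me^{2r})$ bad events, so the conditional probability of crossing no wall is at most $2(3/4)^m(1.1)^m$. We choose $M$ to make this at most $\vre/2$. Averaging over the segments of length $M/2$ along a closed geodesic, we obtain a colouring that satisfies (ii).
\end{proof}

Fix one of these multicurves. A \emph{type} $z$ is a $\Gamma$-orbit of ordered pairs $(A,A')$ of distinct walls of a common chamber $\Omega$ with $d(A,A')\le M$. There are finitely many types. For each of them we now construct a deformation of $\Gamma$, assuming that the systole exceeds a large multiple of $M$.

Let $\xi_z$ be the midpoint of the common perpendicular of $A$ and $A'$. On each side of this perpendicular, the strip between $A$ and $A'$ contains a ball of radius $4r$ within distance $O(M)$ of $\xi_z$. By (i), the chamber $\Omega$ has a further wall on each side within distance $O(M)$. Repeating this argument once, we find walls $B_1,B_2,B_4$ of $\Omega$ within $O(M)$ of $\xi_z$ such that
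$$
B_1,\ A',\ B_2,\ B_3:=A,\ B_4
$$
are in cyclic order. Join $B_q$ to $B_{q+1}$, for $q$ modulo $4$, by disjoint geodesic arcs within $O(M)$ of $\xi_z$. We choose their ends away from the countably many points where axes of $\Gamma$ cross walls. The arcs cut an octagon out of $\Omega$, and the translates of this octagon under $\Gamma$ are far apart.

For a wall $B$ of a chamber $\Omega$, let $p(\Omega,B)\in\mathbb P^1(\mathbb R)$ be the end of $B$ on the left of a path leaving $\Omega$ through $B$. Let $h_{p,p'}(\lambda)$ be the matrix with eigenvalue $\lambda$ on the line $p$ and $\lambda^{-1}$ on $p'$. With $p_q=p(\Omega,B_q)$, assign $h_{p_q,p_{q+1}}(\lambda^{(-1)^q})$ to an outward crossing of the $q$-th arc, and its inverse to an inward crossing. Assign the conjugate matrices to the translates of the arcs. For $x,y$ in the closure of any chamber $\Omega$, let $E_\Omega(x,y)$ be the ordered product of these matrices along a path in $\Omega$ from $x$ to $y$. It does not depend on the path.

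All arcs in $\Omega$ ending on a wall $B$ carry matrices that fix $p(\Omega,B)$. By the choice of exponents, the two arcs crossed in walking along $B$ past an octagon contribute the eigenvalue $1$ in total. So if $\beta$ generates the stabiliser of $B$ in $\Gamma$ and $x\in B$, then $E_\Omega(x,\beta x)$ is unipotent. Since $\beta$ is hyperbolic, this matrix equals $N\beta N^{-1}\beta^{-1}$ for a unique unipotent $N$ over $\mathbb R[\lambda^{\pm1}]$ fixing $p(\Omega,B)$. Put $N_\Omega(y)=E_\Omega(y,x)N$ for $y\in B$. Doing this for one pair $(\Omega,B)$ in each orbit and translating, we obtain matrices which fix $p(\Omega,B)$ and satisfy
$$
E_\Omega(y,y')=N_\Omega(y)N_\Omega(y')^{-1},\qquad N_{\gamma\Omega}(\gamma y)=\gamma N_\Omega(y)\gamma^{-1}
$$
for $y,y'\in B$ and $\gamma\in\Gamma$. To a crossing from $\Omega$ to $\Omega'$ at $y\in B$ we assign
$$
N_\Omega(y)\,h_{p(\Omega,B),\,p(\Omega',B)}(\mu)\,N_{\Omega'}(y)^{-1}.
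$$
The product $E(x,y)$ of all the matrices along a path in $\mathbb H$ now depends only on its ends, and $E(\gamma x,\gamma y)=\gamma E(x,y)\gamma^{-1}$. Fixing a base point $x_*$, we get a representation
$$
\rho_z:\Gamma\to\SL_2(\mathbb R[\lambda^{\pm1},\mu^{\pm1}]),\qquad\rho_z(\gamma)=E(x_*,\gamma x_*)\gamma .
$$
For real $\lambda,\mu$ near $1$ it is the holonomy of a hyperbolic metric, since such holonomies form an open set \cite{we}. Consequently,
\begin{equation}\label{eq:trace}
\tr\rho_z(\gamma)=\pm\tr\rho_z(\gamma')\quad\text{if $\gamma$ and $\gamma'$ are length-equivalent.}
\end{equation}

Choose $\lambda_z\in\mathbb C^*$ such that $h_{p_1,p_2}(\lambda_z^{-1})$ maps $p(\Omega,A')$ to $p(\Omega,A)$. We substitute $\lambda=\lambda_z+u$ and $\mu=t^{-1/2}$. For $u\in\mathfrak m$ the matrices $E_\Omega$ and $N_\Omega$ fix $o$, so
$$
\Phi^z_u(\Omega)=E(x_*,y)\,o,\qquad y\in\Omega,
$$
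is a well-defined map from chambers to the tree. In the frame $E(x_*,y)$, the image of the chamber behind a wall $B$ lies in the direction $E_\Omega(y,x)p(\Omega,B)$, evaluated at $\lambda_z$, where $x\in B$. Different walls have different ends, and so:
\begin{itemize}
\item[$(*)$] if a ball meets no octagon of type $z$, then the walls of $\Omega$ which meet the ball lead in pairwise different directions from $\Phi^z_u(\Omega)$.
\end{itemize}

Suppose that the axis of $\gamma\in\Gamma$ crosses the walls $A_j$ at the points $x_j$, with $A_{j+n}=\gamma A_j$. Let $\Omega_j$ be the chamber between $A_j$ and $A_{j+1}$. Choose $Y_j\in\SL_2(\mathbb R)$ with columns on $p(\Omega_{j-1},A_j)$ and $p(\Omega_j,A_j)$, in such a way that $Y_{j+n}=\gamma Y_j$. Set
$$
g_j^z=Y_j^{-1}N_{\Omega_j}(x_j)^{-1}E_{\Omega_j}(x_j,x_{j+1})N_{\Omega_j}(x_{j+1})Y_{j+1}.
$$
Up to a monomial factor, the upper left entry of $g^z_j$ is
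$$
\det\bigl(p(\Omega_j,A_j),\,E_{\Omega_j}(x_j,x_{j+1})\,p(\Omega_j,A_{j+1})\bigr).
$$
This is a Laurent polynomial in $\lambda$ which does not vanish at $\lambda=1$. Thus $(g^z_j)$ is a chain of period $n$, and $k^z_j$ is at most twice the number of arcs of type $z$ crossed by $[x_j,x_{j+1}]$. If $(A_j,A_{j+1})$ has type $z$, then $k_j^z\ge1$ by the choice of $\lambda_z$. For this chain $T^z=t^{n/2}\tr\rho_z(\gamma)$, and up to an isometry $f^z_u$ is the path through the points $\Phi^z_u(\Omega_j)$.

\section{Proof of the main theorems}

We begin with Theorem \ref{th:surface}. Given $0<\vre\le1/2$, take $M$ from Lemma \ref{l:curve}. We shall choose $C_0$, then $\eta$, and then $R$. Fix a length-equivalence class of large length $L$. It suffices to count its members that satisfy Lemma \ref{l:curve}(ii) for a fixed multicurve and cross it a fixed number $n$ of times, where $L/(2M)\le n\le L/c$.

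For such a geodesic we use the notation above, and set $\tau_j=d(x_j,x_{j+1})$. We number the walls so that $\tau_{-1}\le M$. At the cost of a factor $O_X(1)$ we may then fix $A_{-1}$ and $A_0$. The walls $A_1,\dots,A_n$ determine the geodesic, and by \emph{step $j$} we mean the choice of $A_{j+1}$ given the earlier walls.

Call $i\in[0,n)$ a site if $\tau_i\le M$ and the average of $\tau_j$ is at most $1/\eta$ over every set of at most $n+1$ consecutive integers containing $i$. Its type is that of $(A_i,A_{i+1})$. By the covering fact, the second condition fails for $O(\eta L)$ indices.

By Lemma \ref{l:curve}(i), a unit ball meets $e^{O(M)}$ octagons of all types together. Hence $\sum_z\sum_{j=1}^nk_j^z\le C_0n$ for some $C_0=e^{O(M)}$, and we may assume that $C_0\ge9$. The orbit $\Gamma\xi_z$ is $R$-separated, so a geodesic segment of length $\tau$ passes within $O(M)$ of at most $1+2\tau/R$ of its points. For an interval $I$ of length at most $n$ containing a site, this gives
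$$
K^z(I)\le8+16(|I|+1)/(\eta R).
$$
Thus \eqref{eq:sparse} holds once $R\ge16P/\eta$, and Proposition \ref{p:sieve} applies. For each geodesic we fix intervals $H$ and triples $(z,\zeta,a)$ as it provides.

Let $y_j$ be the point of $A_j$ nearest to $A_{j-1}$. The formula
$$
\sinh d(x_j,A_{j-1})=\sinh d(A_{j-1},A_j)\cosh d(x_j,y_j)
$$
shows that
\begin{equation}\label{eq:dist}
d(y_j,A_{j+1})\le\tau_{j-1}+\tau_j+C_1
\end{equation}
with an absolute constant $C_1$. Let $J$ be the set of $j\in[0,n)$ for which one of the following holds:
\begin{itemize}
\item $\tau_{j-1}>M$ or $\tau_j>M$;
\item $j$ lies in no $H$, or is an exception in (a) for some $H$;
\item $j$ lies in an interval $H$ of type $z$, and the ball of radius $2M+C_1$ about $y_j$ meets an octagon of type $z$.
\end{itemize}
The first case accounts for at most $2\vre L/M$ indices, and the second for $O(\eta L)$ more. In each $H$ the third adds $O(M)(1+\sum_{j\in H}\tau_j/R)$ more. Hence
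\begin{equation}\label{eq:J}
|J|\le2\vre L/M+O(M\eta L),\qquad
\sum_{j\in J}(\tau_{j-1}+\tau_j)\le6\vre L+O(M^2\eta L).
\end{equation}
We take $\eta=\vre/(200M^2)$, so that both quantities are $O(\vre L)$. The set $J$ and the intervals $H$ can then be chosen in $\exp(O(\vre\log(1/\vre)L))$ ways, and we fix them as well.

We now follow the steps in order. By \eqref{eq:trace}, the zeros of the functions $T^z$ are the same for all members of the class. So on reaching the left end of an interval $H$, we have at most $e^{\eta|H|}$ possibilities for its triple, by \eqref{eq:names}. At a step $j\notin J$ there is no choice. Indeed, let $(z,\zeta,a)$ be the triple of an interval containing $j$, and let $u$ be the point fixed in $\zeta$. By \eqref{eq:dist} the wall $A_{j+1}$ meets the ball of radius $2M+C_1$ about $y_j$. By (a) it leads from $\Phi^z_u(\Omega_j)$ towards the known point $\Phi^z_u(\Omega_a)$. According to $(*)$, only one wall does so.

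To deal with the steps in $J$, give each geodesic the weight
$$
\prod_{j\in J}e^{-2d(y_j,A_{j+1})}.
$$
By Lemma \ref{l:curve}(i), the sum of $e^{-2d(y,A)}$ over all walls $A$ is at most an absolute constant $C_2$, for every $y\in\mathbb H$. Summing step by step, we see that the total weight is at most $C_2^{|J|}e^{2\eta n}$. On the other hand, each weight is at least $e^{-O(\vre L)}$ by \eqref{eq:dist} and \eqref{eq:J}. Altogether the class has
$$
O_X\bigl(L\exp(O(\vre\log(1/\vre)L))\bigr)
$$
members, with an absolute constant in the exponent. As $\vre$ is arbitrary, Theorem \ref{th:surface} follows.

We turn to Theorem \ref{th:free}. Here a type is an unordered pair $z=\{\alpha,\alpha'\}$ of letters with $\alpha'\ne\alpha^{\pm1}$, where a letter is a generator or its inverse. Attach distinct complex numbers $p_w$ to the letters $w\ne\alpha'$, and put $p_{\alpha'}=p_\alpha+u$. Choose $Y_w\in\SL_2(\mathbb C(u))$, regular at $0$, with columns on the lines $p_w,p_{w^{-1}}\in\mathbb P^1$. Then $w\mapsto Y_wD(1)Y_w^{-1}$ defines a representation $\rho_z$ of $F_k$.

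A cyclically reduced word $w_1\cdots w_n$ gives the chain $g_j^z=Y_{w_j}^{-1}Y_{w_{j+1}}$, and $T^z$ depends only on its trace-equivalence class. We have $k_j^z=1$ if $\{w_j^{-1},w_{j+1}\}=z$, in which case we say that $j$ has type $z$, and $k_j^z=0$ otherwise. Given the earlier letters, the direction in which $f_u^z$ leaves $f_u^z(j)$ allows at most two choices for $w_{j+1}$.

We apply Proposition \ref{p:sieve} with $C_0=1/\eta$, taking as sites the indices that have a type and satisfy \eqref{eq:sparse}. An index $j$ without a type has $w_{j+1}=w_j$. If an index $j$ is preceded within distance $C_0P$ by one of the same type, then there are at most $C_0P$ possibilities for $w_{j+1}$. The remaining indices of a given type $z$ are more than $C_0P$ apart. An interval $I$ violating \eqref{eq:sparse} therefore contains at most $1+|I|/(C_0P)<\eta K^z(I)$ of them. By the covering fact, only $O(\eta n)$ of these indices, over all types, fail to be sites.

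Now follow the letters in order as before, recording at each step which case applies. Apart from $O(C_0P)$ initial steps and $O(\eta n)$ others, the number of choices at each step is bounded in terms of $\eta$. The intervals $H$ and their triples contribute a factor $e^{O(n)}$. Hence the class contains
$$
O_{k,\eta}\left((C_3P/\eta)^n(2k)^{C_3\eta n}\right)
$$
words, where $C_3$ is absolute. Taking $\eta$ to be a small multiple of $\vre$, and then $k$ large, we obtain Theorem \ref{th:free}.

In both proofs $C_0/\eta=\vre^{-O(1)}$. The values of $R$ and $k_0$ in Remark \ref{rem} therefore follow from the bound on $P$ at the end of Section 2.

\end{document}
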